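# Equiangular tight frames of $2d$ vectors exist in $\mathbb C^d$ for all large $d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fallon and Iverson conjectured that $\mathbb C^d$ contains an equiangular tight frame of $2d$ vectors for every $d$. We prove this for all sufficiently large $d$, with no arithmetic condition on $d$. In the same range we prove the stronger conjectures of Iverson, Jasper and Mixon: the frame can be made of two circulant blocks, and such frames contain a manifold of dimension $\lceil 3d/2\rceil$.

## 1. Introduction

An *equiangular tight frame* (ETF) is a $d\times N$ matrix whose unit columns attain the Welch bound:
$$|\langle\varphi_i,\varphi_j\rangle|^2=\frac{N-d}{d(N-1)}\qquad(i\ne j).$$
ETFs are the rank-one *equichordal tight fusion frames*, that is, Grassmannian packings attaining the simplex bound of [CHS]. The basic question, stated for instance by Fickus, Iverson, Jasper and King [FIJK], is for which parameters these objects exist. The known infinite families of ETFs, including those in [FIJK], come from algebra or design theory. The case $N=2d$ is conjectured to be free of arithmetic restrictions.

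* **Weak conjecture** (Fallon–Iverson [FI]). A $d\times2d$ ETF exists for every $d$.
* **Medium conjecture** (Iverson–Jasper–Mixon [IJM]). It can be taken *2-circulant*, that is, made of two circulant $d\times d$ blocks.
* **Strong conjecture** [IJM]. For $d\neq4$ there is a $\lceil3d/2\rceil$-dimensional manifold of 2-circulant ETFs.

**Previous results.** Paley conference matrices give a $d\times 2d$ ETF when $2d-1$ is a prime power (see [SH]). The doubling constructions of [FI, IJM] cover odd prime powers $d$, and pass from $d$ to $2d$. Glazyrin [Gl] added product and power constructions. A skew Hadamard matrix of order $4m$ gives $d=2m$, $4m-1$ and $3(4m-1)$ [FI, Gl]; see [Sk] for recent work on such matrices. A computer-assisted proof in [IJM] establishes the three conjectures for $d\le165$.

**Theorem 1.** *There is $d_0$ such that for every $d\ge d_0$ there is a 2-circulant $d\times 2d$ ETF. Near one such frame, the set of 2-circulant $d\times 2d$ ETFs is a smooth real manifold of dimension $\lceil 3d/2\rceil$.*

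Thus each of the three conjectures has at most finitely many exceptions. We do not compute $d_0$. The value given by the proof is enormous, so the conjectures remain open in a finite range.

Tensoring with an orthonormal basis [LS], and viewing $\mathbb C$ as $\mathbb R^2$ [Ho], gives the following.

**Corollary 2.** *For $d\ge d_0$ and every $R\ge1$, some $2d$ equi-isoclinic subspaces of dimension $R$ in $\mathbb C^{dR}$ attain the simplex bound. The same holds in $\mathbb R^{dR}$ when $R$ is even.*

### Reduction to sequences

Write $e(t)=e^{2\pi it}$ and $\hat a(k)=d^{-1/2}\sum_{j\in\mathbb Z_d}a(j)e(-jk/d)$. Call $a$ *Hermitian* if $a(-j)=\overline{a(j)}$, that is, if $\hat a$ is real. We seek $a,b:\mathbb Z_d\to\mathbb C$, with $a$ Hermitian, such that
$$a(0)=0,\qquad |a(j)|=1\ \ (j\ne0),\qquad |b(j)|=1,\qquad \hat a(k)^2+|\hat b(k)|^2=2-\tfrac1d. \tag{1}$$

A pair of circulants is given by its pairs of eigenvalues, which we write as row vectors $z_k\in\mathbb C^2$. Its frame operator is $2I$ exactly when all $|z_k|^2=2$. In that case
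$$z_k^*z_k=I+\sqrt{\tfrac d{2d-1}}\begin{pmatrix}\hat a(k)&\hat b(k)\\ \overline{\hat b(k)}&-\hat a(k)\end{pmatrix}$$
defines a pair $(a,b)$ satisfying the last equation in (1). The map $(z_k)\mapsto(a,b)$ is a product of $d$ Hopf fibrations $S^3\to S^2$. The Gram matrix of the frame is
$$I+(2d-1)^{-1/2}\begin{pmatrix}C_a&C_b\\C_b^*&-C_a\end{pmatrix},$$
where $C_a,C_b$ are the circulants of $a,b$. So the frame is an ETF exactly when (1) holds. It therefore suffices to find a solution of (1) near which the solution set is a manifold of dimension $\lceil d/2\rceil$.

### Outline

Section 2 gives a general criterion for turning an approximate solution of a quadratic system into an exact one. It uses Gaussian steps in tangent directions, with covariance chosen so that the mean of the quadratic term removes the error. Section 3 builds an approximate solution of (1) from chirps. Sections 4 and 5 verify the criterion.

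Chirps with random corrections come from the theory of ultraflat polynomials [Ka, BB]. Deducing exact optimal packings from approximate ones follows [CKM, IJM], where it is done by computer in fixed dimensions. Filling a deficit by the quadratic term of a perturbation is in the spirit of Nash [Na].

**Conventions.** Throughout, $d\to\infty$ and $\ell=\log d$. A quantity is *negligible* if it is $O(\ell^{-p})$ for every fixed $p$, uniformly in all indices. The constants $c,C>0$ may change from line to line. Unmarked norms are Euclidean or operator norms, and $\|\cdot\|_F$ is the Frobenius norm.

## 2. From approximate to exact solutions

Let $H$ be a real Euclidean space and $\mathcal I=\mathcal I_1\sqcup\mathcal I_2$ an index set, with $\dim H,|\mathcal I|\le3d$. For $\alpha\in\mathcal I$, let $U_\alpha$ be a linear map from $H$ to a Euclidean space of dimension at most 3, and let $v_\alpha$ be a vector in that space. Assume
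$$\sum_{\mathcal I_1}U_\alpha^*U_\alpha=\sum_{\mathcal I_2}U_\alpha^*U_\alpha=I,\qquad \sum_{\mathcal I_1}U_\alpha^*v_\alpha=\sum_{\mathcal I_2}U_\alpha^*v_\alpha. \tag{2}$$

For $x\in H$, $\mu\in\mathbb R^{\mathcal I}$ and an operator $X$ on $H$, put
$$q(x)_\alpha=|v_\alpha+U_\alpha x|^2,\qquad Q(x)_\alpha=|U_\alpha x|^2,\qquad \|x\|_\infty=\max_\alpha|U_\alpha x|,$$
$$(\operatorname{diag}X)_\alpha=\operatorname{tr}(U_\alpha XU_\alpha^*),\qquad E_\mu=\sum\mu_\alpha U_\alpha^*U_\alpha,$$
$$J_x\mu=E_\mu x,\qquad A\mu=\sum\mu_\alpha U_\alpha^*v_\alpha,\qquad A_x=A+J_x .$$
Then $J_x^*y=J_y^*x$ and
$$q(x+y)=q(x)+2A_x^*y+Q(y).$$

Let $\sigma$ be $-1$ on $\mathcal I_1$ and $1$ on $\mathcal I_2$, and let $Z=\sigma^\perp$. By (2), the vectors $Q(x)$, $A_x^*y$ and $\operatorname{diag}X$ all lie in $Z$. Also
$$\|E_\mu x\|^2\le2\sum_\alpha\mu_\alpha^2|U_\alpha x|^2. \tag{3}$$
Hence $\|J_x\|\le\sqrt2\|x\|_\infty$, $\|E_\mu\|\le2\|\mu\|_\infty$ and $\|E_\mu\|_F\le\sqrt6\|\mu\|$. For $m=1,2$, Cauchy–Schwarz gives
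$$\sum_{\beta\in\mathcal I_m}\Bigl|\|U_\alpha XU_\beta^*\|_F^2-\|U_\alpha X'U_\beta^*\|_F^2\Bigr|\le\|U_\alpha(X-X')\|_F\,\|U_\alpha(X+X')\|_F. \tag{4}$$

**Theorem 3.** *Suppose that for each large $d$ we have such a system and a target $t\in\mathbb R^{\mathcal I}$ with the following properties.*

* **(H1)** *$t-q(0)\in Z$, and $\|t-q(0)\|_\infty$ is negligible.*
* **(H2)** *For each standard basis vector $e_\alpha$ there is $y_\alpha\in H$ with $\|y_\alpha\|\le\ell$ and $\|A^*y_\alpha-e_\alpha\|$ negligible.*
* **(H3)** *There are an operator $0\preceq\Sigma\preceq\ell^2I$ and a vector $h\in H$ such that $\|A^*\Sigma^{1/2}\|$ is negligible, $\|h\|_\infty=O(1)$, and $\|\operatorname{diag}\Sigma-A^*h\|_\infty=O(\ell^{-3})$.*
* **(H4)** *The matrix $M_{\alpha\beta}=\|U_\alpha\Sigma U_\beta^*\|_F^2$ satisfies $\|\mu\|_\infty\le C\|M\mu\|_\infty$ for all $\mu\in Z$.*

*Then for all large $d$ there is $x\in H$ with $q(x)=t$ and $A_x^*H=Z$.*

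**Proof.** Put $Y=\Sigma^{1/2}$ and $g=A^*h$. For a large fixed $p$, set
$$\delta=\ell^{-p},\qquad\rho=\delta^2,\qquad\tau_0=\rho^2\delta^{1/2}.$$
We write $\tilde O(X)$ for a quantity bounded by $\ell^CX$, with $C$ independent of $p$.

We use one Gaussian estimate repeatedly. Let $\zeta$ be a centred Gaussian vector whose covariance has norm $\tilde O(1)$, and let $\phi=Q(\zeta)-\mathbb EQ(\zeta)$. For fixed $\mu$, the number $\mu\cdot\phi$ is the centred version of $\langle\zeta,E_\mu\zeta\rangle$. By the Hanson–Wright inequality [RV], it is $\tilde O(\|\mu\|)$ with probability $1-O(d^{-2})$. So for any fixed linear $G:Z\to H$, with probability $1-o(1)$,
$$\|\zeta\|_\infty=\tilde O(1),\qquad\|G\phi\|_\infty=\tilde O(\|G\|). \tag{5}$$

**Step 1: prescribing variances.** *Suppose that $\max_\alpha\|U_\alpha(\tilde Y-Y)\|\le\ell^{-5}$, that $g'\in Z$, and that $\|g'-g\|_\infty\le2\ell^{-3}$. Then $\operatorname{diag}(\tilde YD\tilde Y^*)=g'$ for some $D$ with $\frac12I\preceq D\preceq2I$.*

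Take $D=I+YE_\mu Y$. Then
$$\operatorname{diag}(\tilde YD\tilde Y^*)=\operatorname{diag}(\tilde Y\tilde Y^*)+\tilde M\mu,\qquad \tilde M_{\alpha\beta}=\|U_\alpha\tilde YYU_\beta^*\|_F^2 .$$
The matrix $\tilde M$ maps into $Z$, and $\|\tilde M-M\|_{\infty\to\infty}=O(\ell^{-2})$ by (4). Moreover $\operatorname{diag}(\tilde Y\tilde Y^*)=g+O(\ell^{-3})$ entrywise. By (H4) there is a solution with $\|\mu\|_\infty=O(\ell^{-3})$, and then $\|D-I\|=O(1/\ell)$.

Note also that $\mu^TM\mu=\|YE_\mu Y\|_F^2\ge0$. Applying (H4) to eigenvectors gives $\mu^TM\mu\ge c\|\mu\|^2$ on $Z$.

**Step 2: a first random step.** Let $V\subseteq Z$ be spanned by the eigenvectors of $A^*A|_Z$ with eigenvalue at most $\delta^2$, and let $P$ be the orthogonal projection onto $V$. There is $G:Z\to H$ with $A^*G=I-P$ and $\|G\|\le1/\delta$. By (H2), $\|Pe_\alpha\|=\tilde O(\delta)$ for every $\alpha$.

By Step 1, choose a centred Gaussian $\zeta$ with covariance $\Sigma_1=YDY$ and $\mathbb EQ(\zeta)=g$. For fixed $w\in H$, (3) gives
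$$\mathbb E\|PJ_\zeta^*w\|^2\le\|\Sigma_1\|\,\|J_wP\|_F^2\le2\|\Sigma_1\|\sum_\alpha|U_\alpha w|^2\|Pe_\alpha\|^2=\tilde O(\delta^2)\|w\|^2. \tag{6}$$

Define $B=B(\zeta)=YJ_\zeta P$ and $\kappa=\max_\alpha\|U_\alpha YB\|_F$. By (6) and Gaussian tail bounds, $\mathbb E\kappa=\tilde O(\delta)$. Also $\mathbb E\|B\|=\tilde O(1)$. For $\mu\in V$,
$$\mathbb E\|B\mu\|^2\ge\tfrac12\mu^TM\mu\ge c\|\mu\|^2 .$$

We show that $B^*B$ concentrates. Let $B'=B(\zeta')$ be an independent copy. Jensen's inequality and the change of variables $(\zeta\pm\zeta')/\sqrt2$ give
$$\mathbb E\|B^*B-\mathbb EB^*B\|\le\mathbb E\|B^*B-B'^*B'\|\le2\,\mathbb E\|B^*B'\|.$$
Given $\zeta$, the matrix $X=B^*B'$ is centred Gaussian. By [Tr, Theorem 4.1.1],
$$\mathbb E'\|X\|\le C\sqrt\ell\,\max\bigl(\|\mathbb E'XX^*\|,\|\mathbb E'X^*X\|\bigr)^{1/2}.$$
By (6), $\|\mathbb E'XX^*\|=\tilde O(\delta^2)\|B\|^2$. By (3), for $\mu\in V$,
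$$\mathbb E'\|X\mu\|^2\le\|\Sigma_1\|\,\|E_\mu YB\|_F^2=\tilde O(\kappa^2)\|\mu\|^2 .$$
Therefore $\mathbb E\|B^*B-\mathbb EB^*B\|=\tilde O(\delta)$.

We can now fix $\zeta$ so that (5) holds, $\|A^*\zeta\|_\infty$ is negligible, and
$$\|P\phi\|_\infty=\tilde O(\delta),\qquad\kappa=\tilde O(\delta),\qquad\|B\mu\|\ge c\|\mu\|\quad(\mu\in V).$$
Set
$$x_1=\rho\zeta-\tfrac12\rho^2G\phi-\tfrac12(\rho^2+\tau_0)h .$$
Then $\|x_1-\rho\zeta\|_\infty=\tilde O(\rho\delta)$, so $Q(x_1)=\rho^2(g+\phi)+\tilde O(\rho^2\delta)$ entrywise. Expanding $q(x_1)$ gives
$$\|t-q(x_1)-\tau_0g\|_\infty=\tilde O(\rho^2\delta)\le\tau_0\ell^{-3}. \tag{7}$$

**Step 3: control of the derivative near $\rho\zeta$.** Let $\mathcal B=\{x:\|x-\rho\zeta\|_\infty\le\rho\delta^{1/5}\}$. For $\xi\in H$ and $\nu\in Z\ominus V$, put
$$\mathcal Y(\xi,\nu)=Y\xi+\delta^{3/2}G\nu,\qquad \mathcal S=\rho^{-1}P+\delta^{-3/2}(I-P).$$
For $x\in\mathcal B$ and $\|(\xi,\nu)\|\le1$,
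$$\mathcal SA_x^*\mathcal Y(\xi,\nu)=B^*\xi+\nu+\tilde O(\delta^{1/5}). \tag{8}$$
To see this, write $A_x^*=A^*+\rho J_\zeta^*+J_{x-\rho\zeta}^*$. The first term contributes $\nu$ plus a negligible error. The second contributes $B^*\xi+\tilde O(\delta^{1/2})$. The third contributes $\tilde O(\delta^{1/5})$.

So $\mathcal SA_x^*\mathcal Y$ has a right inverse $\Omega_x$ on $Z$ of norm $O(1)$. Then $G_x=\mathcal Y\Omega_x\mathcal S$ is a right inverse of $A_x^*$ of norm $\tilde O(1/\rho)$.

Let $P'$ be the orthogonal projection onto $\ker B^*$, and put
$$Y_x=YP'-G_xA_x^*YP'.$$
Then $A_x^*Y_x=0$. By (8), $\|Y_x-YP'\|=\tilde O(\delta^{1/5})$. Since $B$ is bounded below on $V$, we have $\|U_\alpha Y(I-P')\|=O(\kappa)$. For $p$ large, Step 1 therefore applies to $\tilde Y=Y_x$.

**Step 4: iteration.** Suppose that $x\in\mathcal B$, $0<\tau\le\tau_0$ and
$$\|t-q(x)-\tau g\|_\infty\le\tau\ell^{-3}.$$
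Put $g'=\frac2\tau(t-q(x))-g\in Z$. By Step 1 there is a centred Gaussian $\zeta'$, with covariance $Y_xDY_x^*$, such that $\mathbb EQ(\zeta')=g'$. It satisfies $A_x^*\zeta'=0$.

Let $\phi'=Q(\zeta')-g'$. Choose an outcome satisfying (5) for $G_x$, and set
$$x'=x+\sqrt{\tau/2}\,\zeta'-\tfrac\tau4G_x\phi' .$$
Then $\|x'-x\|_\infty=\tilde O(\sqrt\tau)$ and, entrywise,
$$q(x')=q(x)+\tfrac\tau2g'+\tilde O(\tau^{3/2}/\rho)=t-\tfrac\tau2g+\tilde O(\tau\delta^{1/4}).$$
So the assumed inequality holds for $x'$ with $\tau/2$ in place of $\tau$.

Start from (7) and repeat. The total displacement is $\tilde O(\sqrt{\tau_0})=\tilde O(\rho\delta^{1/4})$, so all iterates stay in $\mathcal B$. Their limit $x\in\mathcal B$ satisfies $q(x)=t$, and $A_x^*$ is onto $Z$ by Step 3. ∎

## 3. An approximate solution

Put $n=\lfloor\ell^{1/4}\rfloor$ and $K=2\lceil e^{n^2}\rceil$. Then $e^{-cn}$ and $C^nK^{-c}$ are negligible, while $K^{Cn}=d^{o(1)}$.

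### Stationary phase

**Lemma 4.** *Let $T$ be a nonsingular symmetric integer $l\times l$ matrix of signature $\varsigma$, and let $u\in d^{-1}\mathbb Z^l$. Let $F$ be smooth and compactly supported in $(0,1)^l$, with 2-periodic extension $\sum_{\eta\in\frac12\mathbb Z^l}F_\eta e(\eta\cdot x)$. Then*
$$d^{-l/2}\sum_{j\in\mathbb Z^l}F(j/d)\,e\Bigl(\frac{j^TTj}{2d}-u\cdot j\Bigr)=\frac{e(\varsigma/8)}{|\det T|^{1/2}}\sum_{x:\,Tx-u\in\mathbb Z^l}F(x)\,e\Bigl(-\frac d2x^TTx\Bigr),$$
*up to an error of at most $\pi2^l|\det T|^{1/2}\|T^{-1}\|\,d^{-1}\sum_\eta|\eta|^2|F_\eta|$.*

**Proof.** Reciprocity for Gauss sums [DT, Theorem 1], with matrix $2T$ and modulus $2d$, states that for $\psi\in(2d)^{-1}\mathbb Z^l$,
$$\sum_{j\in\mathbb Z^l/2d\mathbb Z^l}e\Bigl(\frac{j^TTj}{2d}+\psi\cdot j\Bigr)=\frac{d^{l/2}e(\varsigma/8)}{|\det T|^{1/2}}\sum_{p\in\mathbb Z^l/2T\mathbb Z^l}e\Bigl(-\frac d2(p-\psi)^TT^{-1}(p-\psi)\Bigr).$$
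Take $\psi=\eta/d-u$ and write $x=T^{-1}(p+u)$. The phase on the right becomes
$$-\tfrac d2x^TTx+\eta\cdot x-\tfrac1{2d}\eta^TT^{-1}\eta .$$
Multiply by $F_\eta$ and sum over $\eta$. Dropping the last term of the phase costs the stated error. ∎

In our applications $l\le n$, both $|\det T|$ and $\|T^{-1}\|$ are at most $C^n$, and $F$ is a product of one-variable (matrix) functions with $C^4$ norms $O(K^8)$. The error is then $K^{O(n)}/d=O(d^{-1/2})$.

### Random data

Cut $\mathbb T=\mathbb R/\mathbb Z$ into the $K$ *arcs* $(r/K,(r+1)/K)$. A *cell* is the union of an arc and its negative. Since $K$ is even, there are $K/2$ cells. Choose the following independently.

* Functions $\theta,\chi$ that are constant on each arc, with independent uniform values in $[0,2\pi)$.
* A function $s$ with values $\pm1$ that is constant on each interval $(r/2K,(r+1)/2K)$ and satisfies $s(-x)=s(x+\frac12)=-s(x)$. For each cell, one uniform sign determines $s(x)$ for all $x$ with $2x$ in that cell.

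Values at the endpoints of the intervals will not matter.

Fix a smooth, even, $1/K$-periodic function $w:\mathbb T\to[0,1]$ with $\|w\|_{C^4}=O(K^8)$. Choose it to vanish within $K^{-2}$ of $K^{-1}\mathbb Z$, and to equal 1 beyond distance $2K^{-2}$. Points with $w<1$ are *edge points*. A frequency $k$ is an *edge* if $k/d$ is an edge point, and a time $j$ is an *edge* if $2j/d$ is. There are $O(d/K)$ edges.

With $x=j/d$ and $y=2s(x)x$, define
$$a_0(j)=\exp\bigl(is(x)[2\pi j^2/d+\theta(y)]\bigr),\qquad b_0(j)=-is(x)e^{i\chi(y)}a_0(j).$$
Note that $y$ is an even function of $x$.

Let $0\le k<d$ and $\xi=k/d$. If $\xi$ lies in an arc, exactly one $m=m(\xi)\in\{0,1\}$ has $s((\xi+m)/2)=1$. Define $\psi_k^0$ by $e^{i\psi_k^0}=e(\frac18-\frac d4(\xi+m)^2)\,e^{i\theta(\xi)}$. Then
$$e^{2i\psi^0_k}=i(-1)^{md}\,e(-k^2/2d)\,e^{2i\theta(\xi)}. \tag{9}$$

Apply Lemma 4 with $T=(2)$ on $\{s=1\}$ and with $T=(-2)$ on $\{s=-1\}$. The two stationary points are $\pm(\xi+m)/2$, and both have $y=\xi$. Hence the Fourier transform of $w(2x)(a_0,b_0)$ is
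$$\sqrt2\,w(\xi)\bigl(\cos\psi^0_k,\ e^{i\chi(\xi)}\sin\psi^0_k\bigr)+O(d^{-1/2}).$$

### Filling the edges

Fix any outcome of the random data.

At time edges, replace the factor $w$ by $w\pm i\sqrt{1-w^2}$, with fresh independent signs. In the first sequence do this for $0<j<d/2$, and extend by Hermitian symmetry. Give the first sequence the value 0 at $j=0$ and, for even $d$, the value 1 at $j=d/2$.

Next, at frequency edges, add $\pm ie^{i\chi(\xi)}\sqrt{2-2w(\xi)^2}$ to the transform of the second sequence.

By Hoeffding's inequality, the signs can be chosen so that each of these two changes is $O(\sqrt{\ell/K})$ uniformly in the other domain. We obtain a pair $z=(a_1,b_1)$, unimodular sequences $a_*,b_*$, and unit vectors
$$\nu_k=(\cos\psi_k,\ e^{i\chi_k}\sin\psi_k)\in\mathbb R\oplus\mathbb C=\mathbb R^3,$$
with the following properties.

* $a_*$ is Hermitian, and $a_*(j)=1$ if $2j=0$. Also $a_1(0)=0$, and $a_1=a_*$ elsewhere.
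* $b_1(j)-b_*(j)$ and $(\hat a_1(k),\hat b_1(k))-\sqrt2\nu_k$ are negligible.
* Off the edges, $a_*=a_0$, $b_*=b_0$, $\psi_k=\psi^0_k$ and $\chi_k=\chi(k/d)$.

### The quadratic system

Let $H_0$ be the real Euclidean space of pairs $(a,b)$ with $a$ Hermitian. Let $H$ be the subspace on which $a(j)=0$ whenever $2j=0$. The set $\mathcal I_1$ consists of the *time* indices and $\mathcal I_2$ of the *frequency* indices below.

| index $\alpha$ | $U_\alpha(a,b)$ | $t_\alpha$ | $\nu_\alpha$ |
|---|---|---|---|
| time, $0<j<d/2$ | $\sqrt2\,a(j)$ | $2$ | $a_*(j)$ |
| time, $j\in\mathbb Z_d$ | $b(j)$ | $1$ | $b_*(j)$ |
| frequency, $k\in\mathbb Z_d$ | $(\hat a(k),\hat b(k))$ | $2-1/d$ | $\nu_k$ |

Put $v_\alpha=U_\alpha z$. It equals $\sqrt{t_\alpha}\,\nu_\alpha$ up to a negligible error. The restrictions of the $U_\alpha$ to $H$ satisfy (2). By Parseval, $\sigma\cdot q(0)=\sigma\cdot t$: both are 1 for even $d$ and 0 for odd $d$. Thus **(H1) holds**. For $x\in H$, the equation $q(x)=t$ says exactly that $z+x$ solves (1).

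### Two operators

Define two self-adjoint contractions on $H_0$. The first is the reflection
$$R(a,b)=(-a_*^2\bar a,\ -b_*^2\bar b).$$
It equals $-I$ on $H^\perp$. The second, $L$, multiplies $(\hat a(k),\hat b(k))\in\mathbb R^3$ by $L(\psi_k,\chi_k)$, where
$$L(\psi,\chi)=O_\chi\begin{pmatrix}-\cos2\psi&-\sin2\psi&0\\-\sin2\psi&\cos2\psi&0\\0&0&-\cos2\psi\end{pmatrix}O_\chi^T$$
and $O_\chi$ rotates the last two coordinates through the angle $\chi$. The bottom right entry is chosen so that there is no term constant in $\psi$:
$$L(\psi,\chi)=e^{2i\psi}\Lambda_\chi+e^{-2i\psi}\overline{\Lambda_\chi}$$
for a matrix $\Lambda_\chi$.

We say that $R$ has *time type* and $L$ has *frequency type*. Define $N_\alpha$ by $U_\alpha(I+R)=N_\alpha U_\alpha$ at time indices, and by $U_\alpha(I+L)=N_\alpha U_\alpha$ at frequency indices. Then $N_\alpha\nu_\alpha=0$. The eigenvalues of $N_\alpha$ are $0,2$ at a time index. At frequency $k$ they are $0,2,2S_k$, where $S_k=\sin^2\psi_k$.

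## 4. Alternating words in $L$ and $R$

Write $b=h_1+ih_2$ with $h_1,h_2$ Hermitian, and put $\mathbf h=(a,h_1,h_2)$. This identifies the complexification of $H_0$ with the functions $\mathbb Z_d\to\mathbb C^3$. Off the edges $b_*^2=-e^{2i\chi(y)}a_0^2$, so
$$(R\mathbf h)(j)=a_0(j)^2\,\Theta_{\chi(y)}\,\mathbf h(-j),\qquad\Theta_\chi=O_\chi\operatorname{diag}(-1,1,-1)O_\chi^T .$$

Define $R^\flat$ at all times by this formula multiplied by $w(2j/d)$. Define $L^\flat$ by the Fourier multiplier $w(\xi)L(\psi_k^0,\chi(\xi))$. These self-adjoint contractions agree with $R$ and $L$ off the edges. By (9), their multipliers are
$$\sum_{\varepsilon=\pm1}e(2\varepsilon j^2/d)F^R_\varepsilon(j/d)\qquad\text{and}\qquad\sum_{\varepsilon=\pm1}e(-\varepsilon k^2/2d)F^L_\varepsilon(k/d),$$
where
$$F^R_\varepsilon(x)=1_{s(x)=\varepsilon}\,w(2x)\,e^{2i\varepsilon\theta(2\varepsilon x)}\,\Theta_{\chi(2\varepsilon x)},$$
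$$F^L_1(\xi)=\overline{F^L_{-1}(\xi)}=i(-1)^{m(\xi)d}\,w(\xi)\,e^{2i\theta(\xi)}\,\Lambda_{\chi(\xi)} .$$

With $\psi,\chi$ independent and uniform, define maps on $3\times3$ matrices by
$$\Phi_L(\Xi)=\mathbb E\,L(\psi,\chi)\,\Xi\,L(\psi,\chi),\qquad\Phi_R(\Xi)=\mathbb E\,\Theta_\chi\Xi\,\Theta_\chi .$$
For a word $W$, let $\Phi_W$ be the corresponding composition.

Let $\mathcal D$ be the space of matrices $\operatorname{diag}(z_1,z_2,z_2)$. Direct calculation shows that $\Phi_R$ projects the real symmetric matrices orthogonally onto $\mathcal D$. It also shows that $\Phi_L$ preserves $\mathcal D$ and acts on $(z_1,z_2)^T$ by
$$\mathcal T=\begin{pmatrix}1/2&1/2\\1/4&1/2\end{pmatrix}.$$
The eigenvalues $\frac12\pm\frac1{\sqrt8}$ of $\mathcal T$ lie in $(0,1)$.

A *core* is a word $W$ in $L,R$ of length $0\le l\le n$, together with a type for each of its two ends. We require that the types of the left end, the letters and the right end alternate. Let $W^\flat$ be the same word in $L^\flat,R^\flat$. Let $W^\flat(j,j')$ be its $3\times3$ matrix kernel, in the time or frequency bases prescribed by the ends. We identify $F\otimes\bar F$ with the map $\Xi\mapsto F\Xi F^*$.

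**Proposition 5.** *With probability $1-o(1)$, the following hold for all cores.*

**(a)** *$\|W^\flat(j,j')\|\le C^nd^{-1/2}$.*

**(b)** *$\sum_{j'}\|W^\flat(j,j')\|_F^2\le Ce^{-cl}$ for every $j$.*

**(c)** *Let $W,W'$ have the same end types. Let $\epsilon,\epsilon'$ be signs attached to the two ends, with $-1$ allowed only at an end of time type. Then each scalar component of*
$$W^\flat(j,j')\otimes\overline{W'^\flat(\epsilon j,\epsilon'j')}-d^{-1}\,1_{W=W',\ \epsilon=\epsilon'=1}\,\Phi_W$$
*is a $d\times d$ matrix of operator norm $O(K^{-1/5})$.*

**(d)** *The averages of $S_k$ and $S_k^2$ over $k$ are $\frac12+o(1)$ and $\frac38+o(1)$.*

**Proof.**

*A sum over paths.* Put $x_{l+1}=j'/d$. Put $x_0=j/d$ if the left end has frequency type, and $x_0=-j/d$ if it has time type. Insert Fourier kernels between the letters, and expand each letter over its sign $\varepsilon_m$. For $l\geq1$, each term is $d^{-1/2}$ times a sum as in Lemma 4, with $u=x_0e_1+x_{l+1}e_l$. The matrix $T_\varepsilon$ is tridiagonal. Its off-diagonal entries are $-1$, and its $m$th diagonal entry is $4\varepsilon_m$ at a letter $R$ and $-\varepsilon_m$ at a letter $L$.

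Consider the equations $T_\varepsilon x=u$ over $\mathbb R$. Put $y_m=2x_m$ at positions of time type, and $y_m=x_m$ otherwise. The equations become
$$y_{m+1}=\pm2y_m-y_{m-1}.$$
Along a nonzero solution with $y_0=0$, the numbers $|y_m|$ strictly increase. In particular $T_\varepsilon$ is nonsingular. Since it is an integer tridiagonal matrix with bounded entries, $|\det T_\varepsilon|$ and $\|T_\varepsilon^{-1}\|$ are at most $C^n$.

A *path* is a pair $\pi=(\varepsilon,p)$ with $p\in\mathbb Z^l/T_\varepsilon\mathbb Z^l$. It determines the point $(x_1,\dots,x_l)=T_\varepsilon^{-1}(p+u)\in\mathbb T^l$. Lemma 4 gives
$$\sqrt d\,W^\flat(j,j')=\sum_\pi\omega_\pi F_\pi+O(d^{-1/2}),\qquad F_\pi=\prod_{m=1}^lF^{W_m}_{\varepsilon_m}(x_m). \tag{10}$$
Here $\omega_\pi=\omega_\pi(j,j')$ is deterministic, and $|\omega_\pi|^2=1/|\det T_\varepsilon|$. For $l=0$, formula (10) holds with a single empty path. There are at most $C^n$ paths, which proves (a).

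*Labels.* The $m$th *label* of a path is $\lambda_m=x_m$ at a letter $L$, and $\lambda_m=2\varepsilon_mx_m$ at a letter $R$. The $m$th factor of $F_\pi$ depends only on the random data of the cell containing $\lambda_m$. It depends on $\theta$ only through the scalar $e^{2i\varepsilon_m\theta(\lambda_m)}$.

Each label is an affine function of $(j/d,j'/d)$ with coefficients in $(\det T_\varepsilon)^{-1}\mathbb Z$. Call its two linear coefficients the *left* and *right slopes*. By the recurrence, both slopes are nonzero and at most 2 in absolute value. Moreover, the absolute right slopes strictly increase along a path.

We use an elementary count. Suppose an affine function has a slope of absolute value between $C^{-n}$ and 4 in some variable, and let that variable run over $d$ consecutive multiples of $1/d$. Then the function is an edge point, or is within $1/K$ of a prescribed point of $\mathbb T$, for a fraction at most $C^n/K$ of the values. We apply this to labels and to their sums and differences. Any nonzero slope of such a function is at least $C^{-n}$ in absolute value.

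*Proof of (b).* Fix $j$. For all but a fraction $C^n/K$ of the $j'$, no label is an edge point, and any two labels with different absolute right slopes lie in different cells. Fix such a $j'$, and suppose that $\mathbb E\,F_\pi\otimes\overline{F_{\pi'}}\ne0$. We claim that $\pi=\pi'$.

The labels of each path lie in distinct cells. Averaging over $\theta$ therefore shows that the labels of $\pi$ and $\pi'$ are matched in pairs, with matched labels in the same arc and carrying the same sign $\varepsilon_m$. Matched labels have the same absolute right slope, so the matching preserves order. Thus $\varepsilon=\varepsilon'$.

Now $\lambda_m-\lambda'_m$ is a multiple of $1/\det T_\varepsilon$, and it is within $1/K$ of an integer. Hence $\lambda_m=\lambda_m'$ in $\mathbb T$. At a letter $R$ this leaves the alternative $x_m'=x_m+\frac12$. That is excluded, because $s(x_m)=s(x'_m)=\varepsilon_m$ would contradict $s(x+\frac12)=-s(x)$. This proves the claim.

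The factors of $F_\pi$ are independent, and $\sum_p|\omega_\pi|^2=1$ for each $\varepsilon$. Summing over $\varepsilon$ gives
$$\mathbb E\Bigl(\sum_\pi\omega_\pi F_\pi\Bigr)\otimes\overline{\Bigl(\sum_\pi\omega_\pi F_\pi\Bigr)}=\Phi_W. \tag{11}$$
Therefore $X_j=d^{-1}\sum_{j'}\|\sum_\pi\omega_\pi F_\pi\|_F^2$ has mean $\operatorname{tr}\Phi_W(I)+O(C^n/K)$. This is at most $Ce^{-cl}$, by the eigenvalues of $\mathcal T$.

Changing the data of one cell affects a fraction at most $C^n/K$ of the terms, so it changes $X_j$ by at most $C^n/K$. By the bounded differences inequality,
$$\mathbb P\bigl(X_j>\mathbb EX_j+K^{-1/4}\bigr)\le\exp(-K^{1/2}/C^n).$$
A union bound over $j$ and $W$ proves (b).

*Proof of (c).* If both words are empty, each component is $0$ or $d^{-1}e(\pm2jj'/d)$, and has norm at most $\sqrt{2/d}$.

Otherwise, replace both kernels by their main terms in (10). This costs $C^nd^{-1/2}$ in operator norm. Call a resulting component $\mathcal K(j,j')$; it is bounded by $C^n/d$.

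Consider the labels of both words as functions of $(j/d,j'/d)$. Call $(j,j')$ *good* if the conditions used in (b) hold and, in addition, labels with different pairs of slopes lie in different arcs. All but a fraction $C^n/K$ of the pairs are good.

At a good pair, the matching argument shows that a nonzero expectation requires $W=W'$ and $\varepsilon=\varepsilon'$. Equality of the slopes, which are nonzero, then forces $\epsilon=\epsilon'=1$. By (11), $\mathbb E\mathcal K(j,j')=0$ at every good pair.

Now expand
$$\|\mathcal K\|^4\le\operatorname{tr}(\mathcal K\mathcal K^*)^2=\sum\mathcal K(j_1,j_1')\,\overline{\mathcal K(j_2,j_1')}\,\mathcal K(j_2,j_2')\,\overline{\mathcal K(j_1,j_2')}.$$
Every label has both slopes nonzero. So for all but a fraction $C^n/K$ of the quadruples, the four pairs are good and their labels occupy four disjoint sets of cells. For these quadruples the four factors are independent and centred. Thus $\mathbb E\|\mathcal K\|^4\le C^n/K$. Markov's inequality and a union bound over $O(n^2)$ matrices prove (c).

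*Proof of (d).* Off the edges, each $\psi_k$ is uniform, and values in different cells are independent. Apply Chebyshev's inequality. ∎

From now on, fix an outcome satisfying Proposition 5.

If $W$ is a core and $\alpha$ has the type of its left end, then
$$\|U_\alpha(W-W^\flat)\|\le C^nK^{-1/2}. \tag{12}$$
To see this, telescope so that each term consists of a $\flat$-prefix, a difference $L-L^\flat$ or $R-R^\flat$, and a contraction. The difference is supported on the $O(d/K)$ edges, and the prefix satisfies (a).

Consequently every alternating word $W$, of any length $|W|$, satisfies
$$\|U_\alpha W\|,\ \|WU_\alpha^*\|\le Ce^{-c\min(|W|,n)}\qquad\text{for every }\alpha. \tag{13}$$
Indeed, a first letter of the same type as $\alpha$ acts within the block $\alpha$ and can be removed. Apply (b) and (12) to the next letters, up to $n$ of them, and bound the remaining letters by 1. The second estimate follows by taking adjoints.

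## 5. Verification of (H2)–(H4)

Let $\Pi_R=(I-R)/2$. Let $\Pi_L$ be the projection onto the span of the vectors $U_\alpha^*\nu_\alpha$ with $\alpha\in\mathcal I_2$, and let $P_H$ be the projection onto $H$. Then $\Pi_R(I+R)=\Pi_L(I+L)=0$. For $x\in H_0$,
$$\|x-P_Hx\|\le\|\Pi_Rx\|,\qquad\|A^*P_Hx\|\le C\bigl(\|\Pi_Rx\|+\|\Pi_Lx\|\bigr)+(\text{negligible})\,\|x\|. \tag{14}$$

### (H2)

Let $\alpha$ be a time index and $u=U_\alpha^*\nu_\alpha$. Put
$$y=\sum_{m<n}(I+L)(RL)^mu=u+\sum_{m<n}(I+R)L(RL)^mu-(RL)^nu .$$
Then $\|y\|\le2n$ and $\Pi_Ly=0$. By (13), $\Pi_Ry-u$ is negligible. So $y_\alpha=t_\alpha^{-1/2}P_Hy$ satisfies (H2). For a frequency index, exchange $L$ and $R$.

### (H3)

Let $r=1-e^{-\sqrt n}$. Summing over all alternating words, including the empty one, define
$$\Sigma_r=\sum_Wr^{|W|}W=(I+rR)(I-r^2LR)^{-1}(I+rL).$$
Since $I-r^2LR=(I+rL)+(I+rR)-(I+rL)(I+rR)$, we have
$$\Sigma_r^{-1}=f(L)+f(R),\qquad f(x)=\frac{1-rx}{2(1+rx)} .$$
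On $[-1,1]$ we have $f>0$ and $f(x)\ge(1-x)^2/16$. Also $f(-1)\ge\frac12e^{\sqrt n}$. Hence $\Sigma_r$ is positive definite, and
$$\|\Pi_R\Sigma_r^{1/2}\|\quad\text{and}\quad\|\Pi_L\Sigma_r^{1/2}\|\quad\text{are negligible.} \tag{15}$$

By (13), and because $e^{\sqrt n-cn}$ is negligible,
$$\Bigl\|\Bigl(\Sigma_r-\sum_{|W|\le n}W\Bigr)U_\alpha^*\Bigr\|\ \text{is negligible},\qquad\|\Sigma_rU_\alpha^*\|=O(1). \tag{16}$$
For $|W|\le n$, (a) and (12) show that $U_\alpha WU_\alpha^*$ is negligible unless $W$ is empty or is the single letter of the same type as $\alpha$. So $(\operatorname{diag}\Sigma_r)_\alpha=\operatorname{tr}N_\alpha$, up to a negligible error.

The norm of $\Sigma_r$ may be too large, so we truncate. Let $\Pi$ be its spectral projection for $(\ell^2,\infty)$. For a unit vector $u$ in the range of $\Pi$, the lower bound on $f$ gives
$$\|Lu-u\|,\ \|Ru-u\|\le4/\ell .$$
Hence $\|\Pi(W-I)\|\le4|W|/\ell$ for every word. Also $\|\Pi U_\alpha^*\|=O(\ell^{-2})$ by (16). Summing over words gives
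$$\|\Pi\Sigma_rU_\alpha^*\|=O(n^2/\ell)=O(\ell^{-1/2}), \tag{17}$$
and therefore
$$0\le(\operatorname{diag}\Pi\Sigma_r)_\alpha\le\ell^{-2}\|\Pi\Sigma_rU_\alpha^*\|_F^2=O(\ell^{-3}).$$

Take
$$\Sigma=P_H\Sigma_r(I-\Pi)P_H,\qquad h=P_H(a_1,2b_1).$$
Then $0\preceq\Sigma\preceq\ell^2I$ and $\|h\|_\infty=O(1)$. By (14) and (15), both $\|\Sigma-\Sigma_r(I-\Pi)\|$ and $\|A^*\Sigma^{1/2}\|$ are negligible.

Up to a negligible error, $(A^*h)_\alpha$ equals 2 at each time index. At frequency $k$ it equals $2\cos^2\psi_k+4\sin^2\psi_k=2+2S_k$. In both cases this is $\operatorname{tr}N_\alpha$. This proves (H3).

### (H4)

**The structure of $M$.** For given end types, let $\mathcal C$ be the sum of the cores with those types:

| end types | $\mathcal C$ |
|---|---|
| time, time | $L+LRL+\cdots$ |
| frequency, frequency | $R+RLR+\cdots$ |
| frequency, time | $I+RL+RLRL+\cdots$ |
| time, frequency | $I+LR+LRLR+\cdots$ |

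Up to $O(1)$ words of length at least $n$, the sum $\sum_{|W|\le n}W$ equals, respectively,
$$(I+R)+(I+R)\mathcal C(I+R),\qquad (I+L)+(I+L)\mathcal C(I+L),$$
$$(I+L)\mathcal C(I+R),\qquad (I+R)\mathcal C(I+L).$$
Combining (4) with (12), (13), (16) and (17), we obtain
$$\|M-M_{\rm loc}-M^\flat\|_{\infty\to\infty}=o(1). \tag{18}$$
Here $M_{\rm loc}$ is diagonal with entries $\gamma_\alpha=\operatorname{tr}N_\alpha^2\in[4,8]$, and
$$M^\flat_{\alpha\beta}=\|N_\alpha U_\alpha\mathcal C^\flat U_\beta^*N_\beta\|_F^2=\operatorname{tr}\bigl(B_\alpha\mathcal C^\flat B_\beta\mathcal C^{\flat*}\bigr),\qquad B_\alpha=U_\alpha^*N_\alpha^2U_\alpha .$$
By (a) and (b), $M^\flat$ has entries at most $C^n/d$ and row sums $O(1)$.

The kernel of $B_\alpha$ is bounded. It is supported on $\{k\}^2$ for a frequency index and on $\{\pm j\}^2$ for a time index. Let $\Xi_\alpha$ be the sum of its diagonal $3\times3$ blocks. Put $p_\alpha=(\Xi_{11},\Xi_{22}+\Xi_{33})^T$, where $\Xi=\Xi_\alpha$. The values are:

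| index | $\Xi_\alpha$ | $p_\alpha^T$ | $\gamma_\alpha$ |
|---|---|---|---|
| time, for $a$ | $\operatorname{diag}(4,0,0)$ | $(4,0)$ | $4$ |
| time, for $b$ | $\operatorname{diag}(0,2,2)$ | $(0,4)$ | $4$ |
| frequency $k$ | $N_k^2$ | $(4S_k,\ 4-4S_k+4S_k^2)$ | $4+4S_k^2$ |

The entry for $\Xi_\alpha$ may fail at the one or two $b$-indices with $2j=0$. Their rows and columns contribute at most $C^nd^{-1/2}$ in operator norm, so we may use the tabulated value there too.

Expand the trace in terms of kernels. On each pair of index classes, $M^\flat$ is a sum of $O(n^2)$ submatrices of the products in (c), each multiplied on both sides by bounded diagonal matrices. By (c), up to an error $O(n^2K^{-1/5})$ in operator norm, $M^\flat$ has entries
$$d^{-1}\sum_{W}\operatorname{tr}\bigl(\Xi_\alpha\Phi_W(\Xi_\beta)\bigr),$$
where $W$ runs over the cores in $\mathcal C$.

This sum is a truncated geometric series in $\mathcal T$. It starts at $\mathcal T^1$ when both indices are time indices, and at $\mathcal T^0$ otherwise. Put
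$$\Delta=\operatorname{diag}(1,\tfrac12),\qquad\Gamma=(I-\mathcal T)^{-1}\Delta=\begin{pmatrix}4&2\\2&2\end{pmatrix},$$
$$(M_0)_{\alpha\beta}=d^{-1}\,p_\alpha^T\bigl(\Gamma-1_{\alpha,\beta\in\mathcal I_1}\Delta\bigr)p_\beta .$$
The tail of the series contributes $O(e^{-cn}/d)$ to each entry. So (18) becomes
$$\|M-M_{\rm loc}-M_0-\mathcal E\|_{\infty\to\infty}=o(1), \tag{19}$$
for a matrix $\mathcal E$ with
$$|\mathcal E_{\alpha\beta}|\le C^n/d,\qquad\|\mathcal E\|_{\infty\to\infty}=O(1),\qquad\|\mathcal E\|\le K^{-1/6}.$$

**Invertibility of the main part.** We claim that
$$M_*:=M_{\rm loc}+M_0+d^{-1}\sigma\sigma^T\succeq cI. \tag{20}$$

Write $\mu=(\lambda,\lambda',f)$ according to the three classes of indices, and let $\langle\cdot\rangle$ denote the average over a class. Put $m_1=(2\langle\lambda\rangle,4\langle\lambda'\rangle)^T$ and $m_2=\langle fp\rangle$. Up to $o(\|\mu\|^2/d)$, the form $d^{-1}\mu^T(M_{\rm loc}+M_0)\mu$ equals
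$$2\operatorname{Var}\lambda+4\operatorname{Var}\lambda'+\langle\gamma f^2\rangle+\Bigl[(m_1+m_2)^T\Gamma(m_1+m_2)-\tfrac12m_1^T\Delta m_1\Bigr]. \tag{21}$$

First suppose that $\langle\gamma f\rangle=0$. The entries of $p_k$ sum to $\gamma_k$, so $m_2=(m,-m)^T$ with $m=\langle4Sf\rangle$. Cauchy–Schwarz gives
$$m^2\le\langle\gamma f^2\rangle\left(\Bigl\langle\frac{4S^2}{1+S^2}\Bigr\rangle-\frac{\langle4S\rangle^2}{\langle\gamma\rangle}\right).$$
By (d) and the concavity of $u\mapsto u/(1+u)$, the last factor is at most $\frac{12}{11}-\frac8{11}+o(1)=\frac4{11}+o(1)$.

The matrix $\Gamma-\frac12\Delta$ is positive definite, and the minimum over $m_1$ of the bracket in (21) is $-\frac{22}{17}m^2$. Since
$$\frac{22}{17}\cdot\frac4{11}=\frac8{17}<1,$$
the form (21) is at least $c\|\mu\|^2/d$ on the hyperplane $\langle\gamma f\rangle=0$.

Next take $\mu=\sigma$. Then $m_1=(-2,-4)^T$ and $m_2=(2,\frac72)^T+o(1)$. Hence
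$$\Gamma(m_1+m_2)=-(1,1)^T+o(1),\qquad \Gamma(m_1+m_2)-\Delta m_1=(1,1)^T+o(1).$$
It follows that $\|(M_{\rm loc}+M_0)\sigma\|_\infty=o(1)$.

A general $\mu$ can be written as $\mu'+a\sigma$, with $\mu'$ in the hyperplane and $|a|=O(\|\mu\|/\sqrt d)$. The form (21) controls $\mu'$, and the term $(\sigma\cdot\mu)^2$ then controls $a$. This proves (20).

**Passing to the sup norm.** The entries of $M_*-M_{\rm loc}$ are $O(1/d)$. So, by (20),
$$4\|\mu\|_\infty\le\|M_*\mu\|_\infty+C\|\mu\|/\sqrt d\le C\|M_*\mu\|_\infty .$$
Thus $M_*^{-1}$ is bounded in both the Euclidean and the sup norm.

Put $X=M_*^{-1}\mathcal E$. Then $\|X\|_{\infty\to\infty}=O(1)$, and
$$\|X^2\mu\|_\infty\le C^nd^{-1/2}\|X\mu\|\le C^nK^{-1/6}\|\mu\|_\infty .$$
Therefore $(I+X)^{-1}=(I-X)(I-X^2)^{-1}$ is bounded in the sup norm, and so is $(M_*+\mathcal E)^{-1}$. By (19), so is $(M+d^{-1}\sigma\sigma^T)^{-1}$. Restricting to $\mu\in Z$ gives (H4).

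### Proof of Theorem 1

Theorem 3 now gives, for all large $d$, a point $x\in H$ with $q(x)=t$ at which the derivative of $q:H\to t+Z$ is onto. So $z+x$ solves (1). By the implicit function theorem, the nearby solutions form a manifold of dimension
$$\dim H-\dim Z=\Bigl(2\lfloor\tfrac{d-1}2\rfloor+2d\Bigr)-\Bigl(\lfloor\tfrac{d-1}2\rfloor+2d-1\Bigr)=\lceil d/2\rceil .$$
By the reduction in Section 1, the 2-circulant ETFs lying over these solutions form a manifold of dimension $d+\lceil d/2\rceil=\lceil3d/2\rceil$. ∎
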